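# Nearest Neighbor Search in Wasserstein Distance via Lifting of Couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ probability distributions with at most $s$ atoms each, we want to retrieve one that is nearly closest to a query in the $p$-Wasserstein distance, without scanning all of them. For $p=1$, logarithmic approximation factors are classical. For $p>1$, Andoni, Naor, and Neiman pointed out in 2016 that no non-trivial algorithm was known, even for the quadratic cost on $\mathbb R^3$. This paper provides one. For all fixed $p\ge1$ and $\varepsilon>0$, we build a data structure whose size grows as $n^{1+\varepsilon}$ and whose query time grows as $n^{\varepsilon}$, up to factors polynomial in $\log n$ and in the size of one input. Its approximation factor is (1) $O(\log s)$ on Euclidean spaces of fixed dimension, (2) $O(\log^{3/2}s)$ on Euclidean spaces of any dimension, and (3) $O(\log^2N)$ on any metric space with $N$ points. The weights of the atoms and the ratios between distances are unrestricted. The construction rests on the fact that couplings can be pushed through a map and lifted back. We use it to send every Wasserstein ball into $\ell_1$, with a Hölder modulus that does not depend on the radius. A few open questions close the paper.

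## I. Introduction

Images, shapes, documents, and data sets are often stored as probability distributions and compared by optimal transport (OT) [2]. A basic task is then to find the stored distribution closest to a new one. A method for this task should be *accurate*, returning an answer whose distance is within a small factor of the best. It should be *fast*, inspecting a vanishing fraction of the database. It should also be *scalable*, with storage that is polynomial, rather than exponential, in the number $s$ of atoms.

For the distance $W_1$, these goals are compatible. Since $W_1(\mathbb P,\mathbb Q)$ is a norm of $\mathbb P-\mathbb Q$, it can be approximated by linear embeddings into $\ell_1$, where hashing is available. This gives logarithmic factors on finite metric spaces [3], [4] and on low-dimensional grids [5], and such embeddings cannot do better [9]. In high dimension, the polylogarithmic bounds of [6], [7] were improved to $\tilde O(\log s)$ in [8].

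For $p>1$, the distance $W_p$ is not a norm, and these methods break down. Andoni, Naor, and Neiman [10] observed that no non-trivial nearest neighbor algorithm was known for $W_2$ on $\mathbb R^3$. They also proved that embeddings into $L_1$ and sketches of constant size cannot achieve a constant factor (see also [11]). Later work has made the popular surrogates of $W_p$ much better understood. These include sliced distances [12], [13], linearized OT [14]–[16], and related embeddings [17]. The resulting comparisons are of Hölder type on a fixed domain, so they do not bound the ratio between the returned and the optimal distance. To the best of our knowledge, all published approximation factors for $p>1$ that meet the other two goals are polynomial in $s$.

In this paper, we obtain logarithmic factors for every $p$. Our starting point is an idea that Aolaritei, Lanzetti, Chen, and Dörfler [1] developed for uncertainty quantification: to understand how an OT ball passes through a map, push the *couplings* forward, and lift them back. We apply it to a randomized quantizer whose resolution is proportional to the distance traveled from the center of the ball. Each distribution then becomes a polytope in $\ell_1$. Pushing couplings forward shows that nearby distributions have nearby polytopes, and lifting them shows that distant distributions have distant polytopes. It remains to choose one point in each polytope in a stable way (see Fig. 1).

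$$
\text{Wasserstein ball}\ \xrightarrow{\ \text{propagate}\ }\ \text{polytopes in }\ell_1\ \xrightarrow{\ \text{select}\ }\ \text{vectors in }\ell_1\ \xrightarrow{\ \text{hash}\ }\ \text{search tree}
$$

*Fig. 1: The stages of the construction.*

The results are the following.

1. **Propagation of couplings.** In Proposition 4, we compare $W_p$ from both sides with the distance between the polytopes.

2. **Lifting of Wasserstein balls.** In Theorem 5, we select a point in each polytope by convex minimization. The resulting map into $\ell_1$ separates distributions whose distance is comparable to the radius of the ball. It is $\frac12$-Hölder relative to that radius, with a constant that grows only logarithmically in $s$.

3. **Nearest neighbor search.** In Theorem 8, we turn this map into a data structure with sublinear query time and near-linear size.

4. **Applications.** In Section V, we derive the factors $O(\log s)$, $O(\log^{3/2}s)$, and $O(\log^2N)$ stated in the abstract.

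Several ingredients are borrowed. Splitting a database by balls and hash functions goes back to [18], and adapting the hash functions to the data goes back to [19]. Hashing a ball after a Hölder change of coordinates was introduced for normed spaces in [20], [21]. Representing a distribution by a transport plan from a reference is the idea of linearized OT [14]. Lifting couplings after adding noise at many scales also appears in [13], for a different purpose. The stability of nearest points in uniformly convex spaces [22] and the use of $\ell_q$ as a proxy for $\ell_1$ [23] are classical. The new part is the construction of Section III, which makes these tools applicable to $W_p$.

### A. Notation and Preliminaries

We fix $p\ge1$ and a metric space $(\mathcal X,d)$. The set of probability distributions on $\mathcal X$ with at most $s$ atoms is $\mathcal P_s(\mathcal X)$. The pushforward of $\mathbb P$ by a map $g$ is $g_\#\mathbb P$, and the set of couplings of $\mathbb P$ and $\mathbb Q$ is $\Gamma(\mathbb P,\mathbb Q)$. Logarithms are natural, and $C$ is a universal constant that may change between statements.

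**Definition 1.** The $p$-Wasserstein distance is given by
$$
W_p(\mathbb P,\mathbb Q)^p:=\min_{\gamma\in\Gamma(\mathbb P,\mathbb Q)}\sum_{y,y'}\gamma(y,y')\,d(y,y')^p .
$$

**Definition 2.** Let $\mathbb P_1,\dots,\mathbb P_n\in\mathcal P_s(\mathcal X)$ be distinct. A randomized data structure solves the *$c$-approximate nearest neighbor problem* if, for each fixed query $\mathbb Q\in\mathcal P_s(\mathcal X)$, it returns with probability at least $2/3$ an index $j$ such that $W_p(\mathbb Q,\mathbb P_j)\le c\min_iW_p(\mathbb Q,\mathbb P_i)$.

Real arithmetic, rounding, elementary functions, evaluations of $d$, and random draws have unit cost. Linear programs (LPs) are counted separately, and all of them have polynomial size. For instance, one evaluation of $W_p$ is an LP with $s^2$ variables.

## II. Wasserstein Balls and Randomized Quantizers

This section collects two known tools. The ball of radius $R$ around $\mathbb P_0\in\mathcal P_s(\mathcal X)$ is
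$$
\mathbb B_R(\mathbb P_0):=\{\mathbb P\in\mathcal P_s(\mathcal X):W_p(\mathbb P_0,\mathbb P)\le R\}.
$$
The first tool is the finitely supported case of [1, Lemma 2 and Proposition 3].

**Lemma 1.** *Let $\mathbb P,\mathbb Q$ be finitely supported distributions on a set, and let $g$ be a map on this set. Then*
$$
(g\times g)_\#\Gamma(\mathbb P,\mathbb Q)=\Gamma(g_\#\mathbb P,g_\#\mathbb Q).
$$
*In particular, if $g$ takes values in a space with metric $d'$, then*
$$
W_p(g_\#\mathbb P,g_\#\mathbb Q)^p=\min_{\gamma\in\Gamma(\mathbb P,\mathbb Q)}\sum_{y,y'}\gamma(y,y')\,d'(g(y),g(y'))^p. \tag{1}
$$

The second tool is a way of rounding points at a prescribed resolution $\tau$. Deterministic rounding is discontinuous, so we allow the output to be random.

**Assumption 1.** There are constants $L,b\ge1$ and a countable set $\mathcal Z$ with the following property. For every $\tau>0$ and $y\in\mathcal X$, there is a distribution $a_\tau(y)$ on $\mathcal Z$ with at most $b$ atoms, computable in time polynomial in $b$, such that

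(i) $\|a_\tau(y)-a_\tau(y')\|_1\le L\,d(y,y')/\tau$;

(ii) if $a_\tau(y)$ and $a_\tau(y')$ have a common atom, then $d(y,y')\le\tau$.

In other terms, $a_\tau$ is a Lipschitz partition of unity, as used for instance in [24].

**Lemma 2.** *Assumption 1 holds in the following cases:*

1. *$\mathcal X=\mathbb R^m$ with the Euclidean distance, $L=3\pi\sqrt m$, and $b=3^m$;*
2. *$\mathcal X$ is any metric space with $N$ points, $L=8\log(N+1)$, and $b=N$.*

In the first case, the quantizer adds bounded noise and rounds to a grid.

## III. Lifting Wasserstein Balls

We now construct a map from $\mathbb B_R(\mathbb P_0)$ to $\ell_1$. Two examples first explain why the usual candidates are inadequate.

### A. Standard Approaches and their Limitations

The embeddings used for $W_1$ are linear, so they see only the difference of two distributions. For $p>1$, this loses a power of $s$.

**Example 1.** On $\mathbb R$, let $\mathbb P=\frac1s\sum_{i=1}^{s}\delta_i$ and $\mathbb Q=\frac1s\sum_{i=2}^{s+1}\delta_i$. Let also $\mathbb P'=\delta_1$ and $\mathbb Q'=(1-\frac1s)\delta_1+\frac1s\delta_{s+1}$. Then $\mathbb P-\mathbb Q=\mathbb P'-\mathbb Q'$, while $W_p(\mathbb P,\mathbb Q)=1$ and $W_p(\mathbb P',\mathbb Q')=s^{1-1/p}$.

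A nonlinear alternative is to represent $\mathbb P$ by the optimal plan from $\mathbb P_0$ to $\mathbb P$. This representation can be discontinuous.

**Example 2.** Let $p=2$, $\mathbb P_0=\frac12(\delta_{(0,1)}+\delta_{(0,-1)})$, and $\mathbb P_\theta=\frac12(\delta_{(1,\theta)}+\delta_{(-1,-\theta)})$. The optimal plan moves the upper atom to the right if $\theta>0$, and to the left if $\theta<0$. Yet $W_2(\mathbb P_\theta,\mathbb P_{-\theta})\le2|\theta|$.

We therefore keep *all* couplings with $\mathbb P_0$ and postpone the choice of one.

### B. Propagation of Couplings

The argument has three stages. Lemma 3 concerns a single pair of points, Proposition 4 concerns sets of couplings, and Theorem 5 concerns a whole ball. Assumption 1 is in force from now on.

Fix a center $\mathbb P_0\in\mathcal P_s(\mathcal X)$ and a relative resolution $\eta\in(0,1]$. For $k\in\mathbb Z$, let $w_k:[0,\infty)\to[0,1]$ be the function that equals $1$ at $2^k$, vanishes outside $(2^{k-1},2^{k+1})$, and is affine on $[2^{k-1},2^k]$ and on $[2^k,2^{k+1}]$. For $t>0$,
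$$
\sum_kw_k(t)=1,\qquad\sum_k2^kw_k(t)=t. \tag{2}
$$
For an atom $x$ of $\mathbb P_0$ and a point $y\in\mathcal X$, define a nonnegative vector $\varphi(x,y)$, indexed by $\operatorname{supp}\mathbb P_0\times\mathbb Z\times\mathcal Z$, by
$$
\varphi(x,y)(x',k,z):=\mathbf 1_{\{x'=x\}}\;2^{kp}\,w_k(d(x,y))\;a_{\eta2^k}(y)(z). \tag{3}
$$
This vector records where a unit of mass starts, roughly how far it travels, and where it ends up to a fraction $\eta$ of that distance. It has at most $2b$ nonzero entries.

**Lemma 3.** *Let $t=d(x,y)$ and $\delta=d(y,y')$. Then*
$$
t^p\le\|\varphi(x,y)\|_1\le(2t)^p,\qquad
\|\varphi(x,y)-\varphi(x,y')\|_1\le\frac{4L}{\eta}\,\delta\,(2t+2\delta)^{p-1}.
$$

To each $\mathbb P\in\mathcal P_s(\mathcal X)$ we attach the polytope
$$
K(\mathbb P):=\Big\{\sum_{x,y}\gamma(x,y)\,\varphi(x,y):\ \gamma\in\Gamma(\mathbb P_0,\mathbb P)\Big\}.
$$

**Proposition 4.** *Let $\mathbb P,\mathbb Q\in\mathcal P_s(\mathcal X)$, $r=W_p(\mathbb P,\mathbb Q)$, and $f\in K(\mathbb P)$.*

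1. *Some $g\in K(\mathbb Q)$ satisfies*
$$
\|f-g\|_1\le\frac{4L}{\eta}\,r\,\big(2\|f\|_1^{1/p}+2r\big)^{p-1}. \tag{4}
$$
2. *Every $g\in K(\mathbb Q)$ satisfies*
$$
r^p\le\eta^p\|f\|_1+4^p\|f-g\|_1. \tag{5}
$$

Inequality (4) comes from pushing a coupling forward, and (5) from lifting one. Since (5) holds for every $f$ and $g$, any choice of representatives of moderate norm separates distant distributions. We can thus devote the choice to stability.

### C. Stable Selection

Set
$$
M:=4bs^2,\qquad q:=1+\frac1{\log M}\in(1,2).
$$
Each polytope involves at most $M/2$ coordinates. By Hölder's inequality, every vector $u$ with at most $M$ nonzero entries satisfies
$$
\|u\|_q\le\|u\|_1\le e\|u\|_q. \tag{6}
$$
The $\ell_q$ norm is strictly convex, so we may define
$$
F(\mathbb P):=\operatorname*{arg\,min}_{f\in K(\mathbb P)}\|f\|_q .
$$

**Theorem 5 (Lifting of balls).** *Let $R>0$, let $\mathbb P,\mathbb Q\in\mathbb B_R(\mathbb P_0)$, and let $r=W_p(\mathbb P,\mathbb Q)$. Then $\|F(\mathbb P)\|_1\le e(2R)^p$ and*
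$$
\frac{(r/R)^p-e(2\eta)^p}{4^p}\ \le\ \frac{\|F(\mathbb P)-F(\mathbb Q)\|_1}{R^p}\ \le\ 6^{p+1}\sqrt{\frac{L\log M}{\eta}\cdot\frac rR}. \tag{7}
$$

In words, take $\eta$ to be a small constant and measure the image in units of $R^p$. Pairs at distance comparable to $R$ stay a constant apart, while pairs at distance much smaller than $R/(L\log M)$ become close. Neither the diameter of $\mathcal X$ nor the weights of the atoms enter the bounds.

*Remark.* The upper bound in (7) must deteriorate with $s$, even on $\mathbb R^3$. By [11, Theorem 1], for $p>1$ the $1/p$-th power of any finite metric embeds into the $p$-Wasserstein space over $\mathbb R^3$ with distortion arbitrarily close to $1$. By approximation, the distributions can be taken finitely supported. Apply this to a 3-regular expander with $k$ vertices. Then $R$ is of order $(\log k)^{1/p}$, adjacent vertices are at distance $O(1)$, and half of all pairs are at distance of order $R$. If (7) held with a constant in place of $\log M$, the edges would be mapped to distances $o(R^p)$, and half of the pairs to distances of order $R^p$. This contradicts the Poincaré inequality for $\ell_1$-valued maps on expanders [26].

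An approximate minimizer is enough for our purposes, and it can be found by linear programming.

**Lemma 6.** *Let $\kappa\in(0,\frac14]$ and $\mathbb P\in\mathbb B_R(\mathbb P_0)$. One LP of size polynomial in $M$ and $1/\kappa$ yields a vector $\tilde F(\mathbb P)\in K(\mathbb P)$ with $\|\tilde F(\mathbb P)-F(\mathbb P)\|_1\le\kappa(2R)^p$. In particular, $\|\tilde F(\mathbb P)\|_1\le3(2R)^p$.*

## IV. Hashing and Search

We first split a database into balanced parts in a way that rarely separates a query from its neighbor. Repeating the split gives a search tree.

### A. Splitting a Database

Fix $\sigma\in(0,1)$ and set
$$
\eta:=\frac1{48},\qquad\kappa:=\frac{\sigma}{36\cdot32^p},\qquad c:=1+\Big(\frac{756\cdot96^p}{\sigma}\Big)^2L\log M. \tag{8}
$$
Let $S\subset\mathcal P_s(\mathcal X)$ be finite, with $|S|\ge2$. For $\mathbb P\in S$, let $\rho(\mathbb P)>0$ be the smallest radius for which the ball around $\mathbb P$ contains more than half of $S$. A *trial* assigns an *address* to every element of $\mathcal P_s(\mathcal X)$, as follows.

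1. Draw a center $\mathbb P_0$ uniformly from $S$ and set $R:=2\rho(\mathbb P_0)$. Draw $R'$ uniformly from $[R/2,R]$.

2. Give the address "out" to every distribution outside $\mathbb B_{R'}(\mathbb P_0)$.

3. For $\mathbb P\in\mathbb B_{R'}(\mathbb P_0)$, compute $\tilde F(\mathbb P)$ with center $\mathbb P_0$ and radius $R$, and consider its subgraph
$$
U(\mathbb P):=\{(i,t):0<t\le\tilde F(\mathbb P)_i\}.
$$
Draw a Poisson process of intensity $\lambda:=6(16/R)^p$ on the union of the sets $U(\mathbb P)$ with $\mathbb P\in S\cap\mathbb B_{R'}(\mathbb P_0)$. The address of any $\mathbb P\in\mathbb B_{R'}(\mathbb P_0)$ is the set of Poisson points in $U(\mathbb P)$.

The intensity refers to counting measure in $i$ and Lebesgue measure in $t$. The trial is *accepted* if no address is shared by more than $\frac34|S|$ members of $S$.

**Proposition 7.** *A trial has the following properties.*

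1. *It is accepted with probability at least $1/4$.*
2. *Fix $\mathbb Q\in\mathcal P_s(\mathcal X)$ and $\mathbb P^*\in S$. With probability at least $1-\sigma$, either $W_p(\mathbb Q,\mathbb P_0)\le c\,W_p(\mathbb Q,\mathbb P^*)$, or $\mathbb Q$ and $\mathbb P^*$ have the same address.*

Thus a query is unlikely to lose its neighbor, unless the center is already a good answer. The trial does not need to know the distance to that neighbor.

### B. The Search Tree

Fix $\varepsilon\in(0,1]$ and take $\sigma=\varepsilon/60$. A tree on $S$ is a leaf if $|S|=1$. Otherwise, we run independent trials until one is accepted and store it at the root. We then build an independent tree on each group of members with a common address. The data structure consists of $\lceil2n^\varepsilon\rceil$ independent trees on the whole database.

A query descends each tree by following its own address. It stops at a leaf, or when no child has that address. It returns the closest of the centers and leaf elements that it has met.

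**Theorem 8 (Nearest neighbor search).** *Let $n\ge2$ and let $\mathcal X$ satisfy Assumption 1. The above data structure solves the $c$-approximate nearest neighbor problem for $W_p$ on $\mathcal P_s(\mathcal X)$, with*
$$
c\le C^p\,\varepsilon^{-2}\,L\log(4bs^2).
$$
*The construction solves $O(n^{1+\varepsilon}\log n)$ LPs in expectation, and a query solves $O(n^\varepsilon\log n)$ LPs. Each LP has size at most $T=\operatorname{poly}(s,b,2^p,1/\varepsilon)$. The expected storage and remaining construction work are $O(Tn^{1+\varepsilon}\log^2n)$, and the remaining work per query is $O(Tn^\varepsilon\log^2n)$.*

*Remark.* Theorem 8 does not conflict with the lower bounds of [10]. Its approximation factor grows with $s$, and every node uses a different map, centered at a database element.

## V. Applications

We now specialize Theorem 8 to three families of ground spaces. In each case, the bounds on time and storage depend on $n$ as in the theorem.

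### A. Euclidean Spaces of Fixed Dimension

The first case of Lemma 2 gives the following result.

**Corollary 9.** *On $\mathcal P_s(\mathbb R^m)$, the approximation factor $C^p\varepsilon^{-2}\sqrt m\,(m+\log s)$ is attainable with $T=\operatorname{poly}(s,3^m,2^p,1/\varepsilon)$.*

For $p=2$ and $m=3$, which is the setting of [10], the factor is $O(\varepsilon^{-2}\log s)$. The logarithmic guarantee familiar from $W_1$ therefore holds for every fixed $p$.

### B. Euclidean Spaces of High Dimension

For large $m$, we begin each trial by pushing all distributions forward through a fresh Gaussian matrix with $O(\log(2s/\varepsilon))$ rows. Such a projection need not preserve the whole database. By (1), it preserves any given distance with high probability, and Proposition 7 involves only two distances from the query.

**Corollary 10.** *On $\mathcal P_s(\mathbb R^m)$, the approximation factor $C^p\varepsilon^{-2}\log^{3/2}(2s/\varepsilon)$ is attainable with $T=\operatorname{poly}(s,m,2^p,1/\varepsilon)$.*

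This factor is independent of both $m$ and $n$. For $p=1$ and uniform weights, the bound $\tilde O(\log s)$ of [8] remains better.

### C. Arbitrary Ground Metrics

The second case of Lemma 2 covers histograms whose bins carry any metric, for example the shortest-path distance of a network.

**Corollary 11.** *If $\mathcal X$ has $N$ points, the approximation factor $C^p\varepsilon^{-2}\log^2(N+1)$ is attainable for all distributions on $\mathcal X$, with $T=\operatorname{poly}(N,2^p,1/\varepsilon)$.*

We do not claim that these factors are optimal, and several *open problems* remain.

**1) The best approximation factor.** The expander in the remark after Theorem 5 suggests $(\log s)^{1/p}$ as a natural target in fixed dimension. Reaching it would require a finer estimate than (4) for small displacements. A constant factor appears to need a different method.

**2) Large exponents.** Our constants are exponential in $p$, and the case $p=\infty$ is not covered.

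**3) Sketching.** The map $F$ depends on a center close to both distributions. It therefore does not give a sketch, which is the other algorithmic question raised in [10].

## Appendix: Proofs

### A. Proofs for Section II

*Proof of Lemma 1.* The image of a coupling under $g\times g$ is a coupling of the images. Conversely, given $\beta\in\Gamma(g_\#\mathbb P,g_\#\mathbb Q)$, define on $\operatorname{supp}\mathbb P\times\operatorname{supp}\mathbb Q$
$$
\gamma(y,y'):=\beta(g(y),g(y'))\,\frac{\mathbb P(y)}{(g_\#\mathbb P)(g(y))}\,\frac{\mathbb Q(y')}{(g_\#\mathbb Q)(g(y'))}.
$$
Each of the two ratios sums to one over a fiber of $g$. Hence $\gamma\in\Gamma(\mathbb P,\mathbb Q)$ and $(g\times g)_\#\gamma=\beta$. Identity (1) follows by a change of variables. ∎

*Proof of Lemma 2.* 1) Let $h=\tau/(3\sqrt m)$ and $\chi(u)=\prod_{i=1}^m\cos(\pi u_i/2)\mathbf 1_{\{|u_i|<1\}}$. The function $\chi$ is Lipschitz, and $\chi^2$ is a probability density. Let $\xi$ have this density, and let $a_\tau(y)$ be the law of $\lfloor y/h+\xi\rfloor\in\mathbb Z^m$. Each coordinate takes at most three values, with explicit probabilities.

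If $z$ is an atom of $a_\tau(y)$, then $|y_i/h-z_i-\frac12|<\frac32$ for all $i$. A common atom therefore forces $|y-y'|\le3h\sqrt m=\tau$, which is (ii).

For (i), let $v=(y'-y)/h$. The partial derivatives of $\chi$ are orthogonal in $L^2$, and each has norm $\pi/2$. Since rounding does not increase total variation,
$$
\|a_\tau(y)-a_\tau(y')\|_1\le\|\chi^2(\cdot-v)-\chi^2\|_{L^1}\le2\|\chi\,\partial_v\chi\|_{L^1}\le2\|\partial_v\chi\|_{L^2}=\pi|v|.
$$

2) Take $\mathcal Z=\mathcal X$ and
$$
v_z(y):=\big((N+1)^{1-2d(y,z)/\tau}-1\big)_+,\qquad V(y):=\sum_zv_z(y),\qquad a_\tau(y)(z):=\frac{v_z(y)}{V(y)}.
$$
Here $V(y)\ge v_y(y)=N$. Every atom $z$ satisfies $d(y,z)<\tau/2$, which gives (ii).

Let $\theta=2\log(N+1)\,d(y,y')/\tau$. Then $v_z(y')+1\ge e^{-\theta}(v_z(y)+1)$, so $v_z(y)-v_z(y')\le\theta(v_z(y)+1)$. By symmetry, we may assume $V(y)\ge V(y')$. Then
$$
\|a_\tau(y)-a_\tau(y')\|_1=2\sum_z\Big(\frac{v_z(y)}{V(y)}-\frac{v_z(y')}{V(y')}\Big)_+\le\frac{2\theta\,(V(y)+N)}{V(y)}\le4\theta. \qquad∎
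$$

### B. Proofs for Section III

*Proof of Lemma 3.* We have $\|\varphi(x,y)\|_1=\sum_k2^{kp}w_k(t)$, which vanishes if $t=0$. For $t>0$, the lower bound follows from (2) and Jensen's inequality. The upper bound holds because $w_k(t)>0$ implies $2^k<2t$.

Let $t'=d(x,y')$, so that $|t-t'|\le\delta$. By Assumption 1(i),
$$
\|\varphi(x,y)-\varphi(x,y')\|_1\le\sum_k2^{kp}|w_k(t)-w_k(t')|+\frac{L\delta}{\eta}\sum_k2^{k(p-1)}w_k(t).
$$
The last sum is at most $(2t)^{p-1}$. For $u\in(2^j,2^{j+1})$,
$$
\sum_k2^{kp}|w_k'(u)|=(1+2^p)\,2^{j(p-1)}\le3(2u)^{p-1}.
$$
Integrating between $t$ and $t'$ bounds the first sum by $3\delta(2t+2\delta)^{p-1}$. The claim follows from $3+L/\eta\le4L/\eta$. ∎

*Proof of Proposition 4.* Write $f=\mathbb E\,\varphi(X,Y)$, where $(X,Y)$ is a coupling of $\mathbb P_0$ and $\mathbb P$. The vectors $\varphi$ are nonnegative, so Lemma 3 gives $\mathbb E\,d(X,Y)^p\le\|f\|_1$.

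1) Given $(X,Y)$, draw $Y'$ from the conditional law, given $Y$, of an optimal coupling of $\mathbb P$ and $\mathbb Q$. Then $g:=\mathbb E\,\varphi(X,Y')$ belongs to $K(\mathbb Q)$. With $t=d(X,Y)$ and $\delta=d(Y,Y')$, we have $\mathbb E\,\delta^p=r^p$. Lemma 3 and the inequalities of Hölder and Minkowski give
$$
\|f-g\|_1\le\frac{4L}\eta\,\mathbb E\big[\delta(2t+2\delta)^{p-1}\big]\le\frac{4L}\eta\,r\,\big(2\|f\|_1^{1/p}+2r\big)^{p-1}.
$$

2) We attach a random label $\Omega$ to $(X,Y)$. If $Y=X$, set $\Omega=(X,*)$. Otherwise, set $\Omega=(X,k,z)$ with probability $w_k(d(X,Y))\,a_{\eta2^k}(Y)(z)$. Define the size of a label by $|(x,k,z)|=2^k$ and $|(x,*)|=0$. Then
$$
d(X,Y)\le2|\Omega|. \tag{9}
$$
Let $\alpha$ be the law of $\Omega$. By (3), $f(\omega)=|\omega|^p\alpha(\omega)$ for every label $\omega=(x,k,z)$.

Write $g=\mathbb E\,\varphi(X',Y')$ for a coupling $(X',Y')$ of $\mathbb P_0$ and $\mathbb Q$, and define $\Omega'$ and $\alpha'$ in the same way. Then
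$$
\sum_\omega|\omega|^p\,|\alpha(\omega)-\alpha'(\omega)|=\|f-g\|_1. \tag{10}
$$

For each $x$, both $\alpha$ and $\alpha'$ give mass $\mathbb P_0(x)$ to the labels that begin with $x$. Hence $(\alpha-\alpha')_+$ and $(\alpha'-\alpha)_+$ give equal mass to these labels, and they can be coupled so that the first component is preserved. Adding the mass $\min(\alpha,\alpha')$ on the diagonal, we obtain a coupling $\beta$ of $\alpha$ and $\alpha'$.

Now apply Lemma 1 to the map $(x,y,\omega)\mapsto\omega$. It lifts $\beta$ to a joint law of $(X,Y,\Omega)$ and $(X',Y',\Omega')$, under which $X=X'$ and $(Y,Y')$ couples $\mathbb P$ and $\mathbb Q$. We estimate the cost of this coupling in two parts.

If $\Omega=\Omega'$, then $d(Y,Y')\le\eta|\Omega|$. For a label $(x,k,z)$, this is Assumption 1(ii), and for a label $(x,*)$ we have $Y=Y'=x$. This event contributes at most $\eta^p\sum_\omega|\omega|^p\alpha(\omega)=\eta^p\|f\|_1$.

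If $\Omega\ne\Omega'$, then (9) and $X=X'$ give
$$
d(Y,Y')^p\le(2|\Omega|+2|\Omega'|)^p\le4^p\big(|\Omega|^p+|\Omega'|^p\big).
$$
On this event, the labels are distributed according to the measures $(\alpha-\alpha')_+$ and $(\alpha'-\alpha)_+$. By (10), it contributes at most $4^p\|f-g\|_1$. Adding the two parts proves (5). ∎

*Proof of Theorem 5.* Put $B=(2R)^p$. By Lemma 3, an optimal coupling of $\mathbb P_0$ and $\mathbb P$ gives an element of $K(\mathbb P)$ with $\ell_1$ norm at most $B$. Hence, by (6),
$$
\|F(\mathbb P)\|_q\le B,\qquad\|F(\mathbb P)\|_1\le eB, \tag{11}
$$
and the same holds for $\mathbb Q$. The lower bound in (7) follows from (5) and (11).

For the upper bound, we use the inequality of Ball, Carlen, and Lieb [25]: for $1<q\le2$ and $u,v\in\ell_q$,
$$
\Big\|\frac{u+v}2\Big\|_q^2+(q-1)\Big\|\frac{u-v}2\Big\|_q^2\le\frac{\|u\|_q^2+\|v\|_q^2}2 .
$$
Take $v=F(\mathbb Q)$ and $u\in K(\mathbb Q)$. Their midpoint lies in $K(\mathbb Q)$, so its norm is at least $\|v\|_q$. Therefore
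$$
\|u-F(\mathbb Q)\|_q^2\le2\log M\,\big(\|u\|_q^2-\|F(\mathbb Q)\|_q^2\big)\qquad\text{for all }u\in K(\mathbb Q). \tag{12}
$$

Write $f=F(\mathbb P)$ and $g=F(\mathbb Q)$. By symmetry, we may assume $\|f\|_q\le\|g\|_q$. Since $r\le2R$ and $\|f\|_1^{1/p}\le2eR$, inequality (4) provides $u\in K(\mathbb Q)$ with
$$
\|f-u\|_q\le\|f-u\|_1\le h:=\frac{4L}{\eta}\,r\,(16R)^{p-1}.
$$
In particular, $\|u\|_q\le\|g\|_q+h$. If $h\le B$, then (11) and (12) give
$$
\|u-g\|_q^2\le2\log M\cdot h(2B+h)\le6hB\log M.
$$
As $\log M\ge1$, it follows that
$$
\|f-g\|_q\le4\sqrt{hB\log M}.
$$
If $h>B$, the same bound holds because $\|f-g\|_q\le2B$. Finally, $hB=32^pR^{2p}Lr/(4\eta R)$, so (6) yields
$$
\|f-g\|_1\le2e\cdot32^{p/2}R^p\sqrt{\frac{L\log M}{\eta}\cdot\frac rR}.
$$
This implies the upper bound in (7). ∎

*Proof of Lemma 6.* Let $B=(2R)^p$ and $J=\lceil128\,\kappa^{-2}M\log M\rceil$. Let $\psi$ be the piecewise affine interpolant of $t^q$ at the points $jB/J$, $0\le j\le J$. On $[0,B]$, the function $\psi$ is a maximum of $J$ affine functions, and $0\le\psi(t)-t^q\le2B^q/J$.

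Let $\tilde F(\mathbb P)$ minimize $\sum_i\psi(f_i)$ over the vectors $f\in K(\mathbb P)$ with all $f_i\le B$. This is an LP of the stated size, in the entries of the coupling and one auxiliary variable per coordinate. By (11), $F(\mathbb P)$ is feasible, so
$$
\|\tilde F(\mathbb P)\|_q^q\le\|F(\mathbb P)\|_q^q+\zeta B^q,\qquad\zeta:=\frac{2M}{J}\le1.
$$
The function $t\mapsto t^{2/q}$ is $4$-Lipschitz on $[0,2]$. Hence $\|\tilde F(\mathbb P)\|_q^2-\|F(\mathbb P)\|_q^2\le4\zeta B^2$. By (6) and by (12) applied to $\mathbb P$,
$$
\|\tilde F(\mathbb P)-F(\mathbb P)\|_1\le eB\sqrt{8\zeta\log M}\le\kappa B.
$$
The last claim follows from (11) and $e+\frac14<3$. ∎

### C. Proofs for Section IV

*Proof of Proposition 7.* Condition on $\mathbb P_0$ and $R'$, and let $\mathbb P,\mathbb P'\in\mathbb B_{R'}(\mathbb P_0)$. Their addresses agree exactly when the symmetric difference of $U(\mathbb P)$ and $U(\mathbb P')$ contains no Poisson point. This set has measure $\|\tilde F(\mathbb P)-\tilde F(\mathbb P')\|_1$. Therefore
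$$
\Pr[\text{same address}]\ge\exp\big(-\lambda\|\tilde F(\mathbb P)-\tilde F(\mathbb P')\|_1\big). \tag{13}
$$
Equality holds if both distributions belong to $S$, since the process then covers both subgraphs.

1) Let $\rho_*=\min_{\mathbb P\in S}\rho(\mathbb P)$. Some ball of radius $\rho_*$ contains more than half of $S$, and each member $\mathbb P$ of $S$ in this ball has $\rho(\mathbb P)\le2\rho_*$. Thus $R\le4\rho_*$ with probability at least $1/2$. Condition on a center with this property and on $R'$.

Call two members of $S$ *far* if their distance is at least $\rho_*$. By the definition of $\rho_*$, each member is far from all but at most $|S|/2$ members, itself included. Let $\mathbb P,\mathbb P'\in S\cap\mathbb B_{R'}(\mathbb P_0)$ be far. By (5) and Lemma 6,
$$
(R/4)^p\le3(R/24)^p+4^p\|\tilde F(\mathbb P)-\tilde F(\mathbb P')\|_1 .
$$
Since $3(R/24)^p\le\frac12(R/4)^p$, the $\ell_1$ distance is at least $\frac12(R/16)^p=3/\lambda$. The two addresses therefore agree with probability at most $e^{-3}$.

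Fewer than $|S|/2$ members have the address "out", because $R'\ge\rho(\mathbb P_0)$. Suppose another address is shared by more than $\frac34|S|$ members. Each of them is then far from more than $\frac14|S|$ of the others, which produces more than $\frac3{16}|S|^2$ ordered far pairs with this address. The expected number of ordered far pairs in $\mathbb B_{R'}(\mathbb P_0)$ with equal addresses is at most $e^{-3}|S|^2$. By Markov's inequality, the trial is rejected with conditional probability at most $\frac{16}3e^{-3}<\frac12$.

2) Let $r=W_p(\mathbb Q,\mathbb P^*)$, and condition on a center with $W_p(\mathbb Q,\mathbb P_0)>cr$. If $R\le(c-1)r$, then both $\mathbb Q$ and $\mathbb P^*$ lie outside $\mathbb B_R(\mathbb P_0)$, and both have the address "out". We may thus assume $r/R<1/(c-1)$.

The distances of $\mathbb Q$ and $\mathbb P^*$ to the center differ by at most $r$. Hence exactly one of them lies in $\mathbb B_{R'}(\mathbb P_0)$ with probability at most $2r/R\le\sigma/3$.

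If both lie in this ball, we apply (13), (7), and Lemma 6. The addresses differ with conditional probability at most
$$
\lambda R^p\Big(6^{p+1}\sqrt{\frac{48L\log M}{c-1}}+2\kappa\,2^p\Big)\le252\cdot96^p\sqrt{\frac{L\log M}{c-1}}+12\cdot32^p\kappa .
$$
By (8), the right-hand side equals $2\sigma/3$. The total probability is at most $\sigma$. ∎

*Proof of Theorem 8.* The bound on $c$ follows from (8) with $\sigma=\varepsilon/60$.

*Correctness.* Fix a query $\mathbb Q$ and a nearest neighbor $\mathbb P^*$, at distance $r$. Call a trial on a set containing $\mathbb P^*$ *bad* if $W_p(\mathbb Q,\mathbb P_0)>cr$ and the addresses of $\mathbb Q$ and $\mathbb P^*$ differ. By Proposition 7,
$$
\Pr[\text{bad}]\le\frac{\varepsilon}{30},\qquad\Pr[\text{accepted}]\ge\frac14. \tag{14}
$$
The trial stored at a node has the law of a trial conditioned on acceptance. Given the trials stored at its ancestors, it is therefore bad with probability at most $2\varepsilon/15$.

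The size of the set shrinks by a factor of at least $4/3$ at each level. The path from the root to the leaf $\{\mathbb P^*\}$ thus has at most $\log n/\log(4/3)\le3.5\log n$ internal nodes. None of them is bad with probability at least
$$
(1-2\varepsilon/15)^{3.5\log n}\ge\exp\big(-\tfrac{4\varepsilon}{15}\cdot3.5\log n\big)\ge n^{-\varepsilon}.
$$
On this event, the query follows the path until it meets a center at distance at most $cr$ or reaches $\mathbb P^*$. The probability that all $\lceil2n^\varepsilon\rceil$ trees fail is at most $e^{-2}<1/3$.

*Cost.* A trial on $S$ solves at most $2|S|$ LPs, and a node needs at most four trials in expectation. By Lemma 6, the expected number of Poisson points in a trial is at most $3\lambda(2R)^p|S|=18\cdot32^p|S|$. Conditioning on acceptance increases this by a factor of at most four.

An address is encoded by listing, for each nonzero coordinate $i$ of $\tilde F(\mathbb P)$, the number of Poisson points $(i,t)$ with $t\le\tilde F(\mathbb P)_i$, omitting zero counts. This list has length at most $M$. We store the Poisson points and the addresses of the children in sorted tables, so that computing and locating an address takes $O(T\log n)$ operations.

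In each tree, the sizes of the sets at the nodes sum to $O(n\log n)$. A query visits $O(\log n)$ nodes and solves at most two LPs at each. Multiplying by the number of trees gives the stated bounds. ∎

### D. Proofs for Section V

Corollaries 9 and 11 follow by inserting the two cases of Lemma 2 into Theorem 8, with $s=N$ in the second case.

*Proof of Corollary 10.* Let $m'=\lceil4\log(240s^2/\varepsilon)\rceil$. At the start of each trial, draw a matrix $A\in\mathbb R^{m'\times m}$ with independent $\mathcal N(0,1/m')$ entries. Run the trial on the distributions $A_\#\mathbb P$, with the quantizer of Lemma 2 on $\mathbb R^{m'}$, and store $A$ with it. The query still ranks its candidates by their original distances.

Almost surely, $A$ is injective on the union of the supports of the database, so the projected distributions are distinct. Proposition 7 then applies conditionally on $A$. In particular, the trial is accepted with probability at least $1/4$. Let $c$ be given by (8), with $L=3\pi\sqrt{m'}$ and $b=3^{m'}$.

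For a fixed vector $u$, the chi-squared tail bounds in [27] give
$$
\Pr\big[\,|Au|\notin[\,|u|/2,\,2|u|\,]\,\big]\le2e^{-m'/4}.
$$
Let $E$ be the event that $A$ changes the distance from each atom of $\mathbb Q$ to each atom of $\mathbb P^*$ or $\mathbb P_0$ by a factor of at most two. The center is drawn independently of $A$, so $E$ fails with probability at most $4s^2e^{-m'/4}\le\varepsilon/60$. On $E$, identity (1) gives
$$
W_p(A_\#\mathbb Q,A_\#\mathbb P^*)\le2W_p(\mathbb Q,\mathbb P^*),\qquad W_p(A_\#\mathbb Q,A_\#\mathbb P_0)\ge\tfrac12W_p(\mathbb Q,\mathbb P_0).
$$
Hence, on $E$, the inequality $W_p(\mathbb Q,\mathbb P_0)>4c\,W_p(\mathbb Q,\mathbb P^*)$ implies the same inequality for the projected distributions with $c$ in place of $4c$. If we define bad trials with $4c$ in place of $c$, they have probability at most $\sigma+\varepsilon/60=\varepsilon/30$.

Thus (14) holds, and the proof of Theorem 8 gives the approximation factor $4c$. Finally, $b=\operatorname{poly}(s/\varepsilon)$ and $L\log M=O(\log^{3/2}(2s/\varepsilon))$. The projections and the original distances add only a cost polynomial in $m$, $s$, and $1/\varepsilon$ per distribution and trial. ∎
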